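\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3.5cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[square,authoryear]{natbib}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}

\title[Irrational contractible fourfolds]{Danielewski cylinders and irrational contractible fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gurjar and Shastri proved that smooth contractible complex surfaces are rational, and the generalized van de Ven question asks whether this remains true in higher dimensions. We show that it fails in every dimension $n\geq 4$, even for unirational affine varieties. Our fourfolds are built from a family of Danielewski surfaces over the affine line. The surfaces vary in moduli and acquire nodes, but their cylinders are locally isomorphic to a constant family, so the family of cylinders extends smoothly across the nodal fibres. The resulting fourfold is contractible, and it is birational to the product of a line with a conic bundle whose discriminant has large degree. We prove that such products are irrational using the minimal model program and the boundedness of Fano varieties.
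\end{abstract}

\maketitle

\section*{Introduction}

Let $W$ be a smooth complex algebraic variety. We call $W$ \emph{contractible} if the manifold $W(\C)$ is contractible. In dimension one the only example is the affine line. Ramanujam found a contractible surface other than $\A^2$ \citep{ramanujam}, and by now many contractible affine varieties are known in all dimensions; see the surveys \citep{zaidenberg,asokostvaer}. A basic tool for producing them is the \emph{affine modification} \citep{kaliman,kz}, in which one chooses a divisor, blows up a subvariety of it, and deletes its strict transform.

Such an operation does not change the function field, and it is natural to wonder how much contractibility says about that field. For surfaces the problem goes back to \citep{vandeven}. It was solved in \citep{gurjarshastri}, where smooth contractible surfaces are shown to be rational. The \emph{generalized van de Ven question} asks whether every smooth contractible complex variety is rational \citep[Question 8]{asokostvaer}. The most familiar obstructions are of no use here. A smooth projective compactification of a contractible variety is simply connected, has no holomorphic forms of positive degree, and has trivial Brauer group. These facts are reviewed in \citep{liuroy}, where the question is stated as open in all dimensions $n\geq 3$ and is answered positively for the Koras--Russell threefolds.

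Our main result is a negative answer in every dimension greater than three.

\begin{thm}\label{main}
For every $n\geq 4$ there exists a smooth contractible complex affine variety of dimension $n$ which is unirational and not rational.
\end{thm}

The function fields of the examples are easy to write down. Let $m\geq 3$ be odd, and let $g_m(u,v)=0$ be the equation of the plane curve
\[
u=s^m,\qquad v=s+s^{m-1}.
\]
This is a rational curve of degree $m$ whose only singularities are nodes. We consider the affine threefold
\[
Y_m=\{x^2-uy^2=g_m(u,v)\}\subset\A^4,
\]
which can be viewed in two ways. Over the $u$-line it is a family of \emph{Danielewski surfaces} $pq=P(v)$, in which $p$ and $q$ are interchanged by monodromy. Over the $(u,v)$-plane it is a conic bundle. The first point of view gives the following.

\begin{thm}\label{contractible}
For every odd $m\geq 3$ there exists a smooth contractible affine fourfold $W_m$ birational to $Y_m\times\A^1$.
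\end{thm}

The family over the $u$-line has nodal fibres at the parameters where roots of $P$ collide, and these fibres contribute to the homology of $Y_m$. The extra factor $\A^1$ allows us to get rid of them. As long as $P$ has simple roots, the cylinder over the surface $pq=P(v)$ depends only on the degree of $P$. This is the phenomenon behind Danielewski's counterexample to cancellation \citep{danielewski,fieseler}. We use it to replace each nodal fibre by a copy of the general fibre.

The second point of view gives irrationality.

\begin{thm}\label{irrational}
For every $j\geq 0$ there exists $m_0$ with the following property. Let $Y$ be a conic bundle over $\P^2$ whose Brauer class is ramified along an irreducible nodal curve of degree at least $m_0$. Then $Y\times\P^j$ is not rational.
\end{thm}

The varieties of Theorem \ref{main} are the products $W_m\times\A^{n-4}$, with $m$ large compared to $n$. The proof shows more: as $m$ grows, they leave every birationally bounded family. A smooth contractible affine variety of dimension $n\geq 3$ is diffeomorphic to $\R^{2n}$ \citep{choudarydimca}, so we obtain:

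\begin{cor}\label{unbounded}
For every $n\geq 4$, the smooth unirational affine varieties diffeomorphic to $\R^{2n}$ are not birationally bounded. In particular, they have infinitely many birational types.
\end{cor}

For $j=0$, the irrationality of conic bundles with large discriminant is a theorem of Sarkisov \citep{sarkisov80,sarkisov82}; see also \citep{prokhorov,kollarcy}. The idea of choosing a discriminant of large degree and small genus is his as well. He used it to construct irrational threefolds with $H^3=0$. For $j=1$, irrationality was recently proved for a class of conic bundles by means of quantum cohomology \citep[Theorem 8.1]{ckpz}, and the corresponding statement for smooth cubic threefolds is the main result of \citep{gongxu}. Our argument is independent of these and applies to every fixed $j$. It rests on \citep{bchm} and on Birkar's boundedness theorems.

The method does not give a value for $m_0$, and we do not know whether the fourfolds $W_m$ are stably rational. The question of van de Ven remains open for three-dimensional varieties. In that dimension our construction only gives a counterexample among smooth algebraic spaces; see Remark \ref{threefold}.

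\subsection*{Outline of the paper}
In Section \ref{sec:cancellation} we construct $W_m$, together with a smooth morphism $W_m\to\A^1$ which is a fibre bundle away from the origin. In Section \ref{sec:contractibility} we compute the monodromy of this bundle and deduce Theorem \ref{contractible}. Both sections are elementary.

Section \ref{sec:irrationality} proves Theorem \ref{irrational} and, up to its last subsection, can be read on its own. We formulate a statement about arbitrary rationally connected fibrations over $\P^2$ and prove it by induction on the dimension. Theorem \ref{main} and Corollary \ref{unbounded} are deduced at the end of that section. Appendix \ref{sec:appendix} states the results on Brauer groups, minimal models and bounded families that we quote.

\section{Cancellation}\label{sec:cancellation}

In this section and the next we fix an odd integer $m\geq 3$ and mostly drop it from the notation.

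\subsection{A nodal plane curve}
Put $\phi(s)=s+s^{m-1}$ and
\[
g(u,v)=\prod_{s^m=u}\bigl(v-\phi(s)\bigr)\in\Z[u,v].
\]
Thus $g$ is the characteristic polynomial of multiplication by $\phi(s)$ on the free $\Z[u]$-module $\Z[u,s]/(s^m-u)$, and $g(0,v)=v^m$. For an $m$th root of unity $\zeta$ we have
\begin{equation}\label{collision}
\phi(\zeta s)-\phi(s)=(\zeta-1)\,s\,(1-\zeta^{-1}s^{m-2}).
\end{equation}
Let $\Xi=\{u\in\C: u^{m-2}=1\}$. By \eqref{collision}, the polynomial $g(u,-)$ has $m$ distinct roots whenever $u\notin\Xi\cup\{0\}$.

\begin{lem}\label{nodal}
The polynomial $g$ is irreducible. The closure $C\subset\P^2$ of $\{g=0\}$ is a nodal curve of degree $m$, and $s\mapsto(s^m,\phi(s))$ extends to its normalization $\P^1\to C$.
\end{lem}

\begin{proof}
The polynomial $g$ is monic in $v$ with generically distinct roots, and its zero set is the image of the $s$-line. Hence it is irreducible. In homogeneous coordinates the parametrization is
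\[
[s:t]\longmapsto[s^m:st^{m-1}+s^{m-1}t:t^m].
\]
It is an immersion at $s=0$ because $\phi'(0)=1$, at infinity by symmetry, and elsewhere because $s\mapsto s^m$ is \'etale. The points $0$ and $\infty$ are not identified with any other point. By \eqref{collision}, if $s\neq s'$ have the same image, then $s'=s^{m-1}$, and by symmetry $s=(s')^{m-1}$. There are finitely many such pairs. So the parametrization is birational, $C$ has degree $m$, and at most two branches pass through any point.

At a double point the slopes $dv/du$ of the two branches are
\[
\frac{s+(m-1)s'}{mu}\qquad\text{and}\qquad\frac{s'+(m-1)s}{mu}.
\]
Their difference is $(m-2)(s'-s)/(mu)\neq 0$.
\end{proof}

\subsection{The conic bundle}
Let $Y=\{x^2-uy^2=g(u,v)\}$. After adjoining a square root $r\neq 0$ of $u$, we may use the coordinates
\begin{equation}\label{split}
p=x+ry,\qquad q=x-ry,
\end{equation}
in which the equation of $Y$ reads $pq=g(u,v)$. In particular $u\colon Y\to\A^1$ is smooth over the complement of $\Xi\cup\{0\}$.

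\begin{lem}\label{conic}
The threefold $Y$ is unirational. The Brauer class $(u,g)\in\Br(\C(u,v))$ of the conic bundle $Y\to\A^2$ is ramified along $C$.
\end{lem}

\begin{proof}
The double cover $pq=g(r^2,v)$ has function field $\C(r,v,p)$. The residue of $(u,g)$ along $C$ is the class of $u=s^m$ in $\C(s)^\times$ modulo squares, which is nontrivial since $m$ is odd.
\end{proof}

We first improve the fibre over $u=0$ by an affine modification. Substitute $x=1+ua$ and $v=1+ub$, and divide the equation by $u$. This gives a hypersurface $X\subset\A^4$, in the coordinates $(u,a,b,y)$, with equation
\[
\frac{(1+ua)^2-uy^2-g(u,1+ub)}{u}=0.
\]
The left hand side is a polynomial because $g(0,1)=1$. At $u=0$ it becomes $2a-y^2-mb-c$ for a constant $c$. So $X\to\A^1$ is smooth along the fibre over $0$, and this fibre is isomorphic to $\A^2$. Over $u\neq 0$ the threefolds $X$ and $Y$ are the same.

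\subsection{Cylinders over Danielewski surfaces}
The next lemma is a relative form of Danielewski's isomorphism of cylinders. For related explicit isomorphisms see \citep{moserpoloni}. We prove it by exhibiting both cylinders as the same affine modification of $\A^3$.

\begin{lem}\label{cylinder}
Let $\Lambda$ be a domain, and let $P_1\in\Lambda[v]$ and $P_2\in\Lambda[s]$ be monic polynomials of positive degree such that $\Lambda[v]/(P_1)\cong\Lambda[s]/(P_2)$ as $\Lambda$-algebras. Then there is an isomorphism of $\Lambda$-schemes
\[
\{pq=P_1(v)\}\times\A^1\cong\{pw=P_2(s)\}\times\A^1.
\]
\end{lem}

\begin{proof}
Let the given isomorphism and its inverse be $v\mapsto\psi_1(s)$ and $s\mapsto\psi_2(v)$. The surjection from $\Lambda[v,s]$ onto the common quotient has kernel
\[
J=\bigl(P_1(v),\,s-\psi_2(v)\bigr)=\bigl(P_2(s),\,v-\psi_1(s)\bigr).
\]
Consider the subalgebra of $\Lambda[p^{\pm1},v,s]$ generated by $p$, $v$, $s$ and $p^{-1}J$. The two sets of generators of $J$ describe it as
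\[
\Lambda\Bigl[p,v,\frac{P_1(v)}{p}\Bigr]\Bigl[\frac{s-\psi_2(v)}{p}\Bigr]
=\Lambda\Bigl[p,s,\frac{P_2(s)}{p}\Bigr]\Bigl[\frac{v-\psi_1(s)}{p}\Bigr].
\]
On each side the last generator is transcendental over the ring preceding it. Since $(p,P_i)$ is a regular sequence, these rings are $\Lambda[p,q,v]/(pq-P_1)$ and $\Lambda[p,w,s]/(pw-P_2)$, respectively.
\end{proof}

\subsection{Construction of the fourfold}
Consider the curves
\[
B_1=\A^1\setminus\Xi,\qquad B_2=\{r\in\A^1: r\neq 0,\ r^{m-2}\neq-1\},
\]
mapped to the $u$-line by the inclusion and by $u=r^2$. Both maps are \'etale. Since $m-2$ is odd, at most one square root of a nonzero number $u$ is excluded from $B_2$, and exactly one is excluded when $u\in\Xi$. So $B_2$ maps onto $\A^1\setminus\{0\}$, and every point of $\Xi$ has a single preimage. Define
\[
W^{(1)}=X|_{B_1}\times\A^1\longrightarrow B_1,\qquad
W^{(2)}=\{pw=s^m-r^2\}\times\A^1\longrightarrow B_2 .
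\]
These are smooth affine morphisms.

Let $\Lambda$ be the coordinate ring of $B_{12}=B_1\times_{\A^1}B_2$. The homomorphism
\[
\Lambda[v]/(g)\longrightarrow\Lambda[s]/(s^m-u),\qquad v\longmapsto\phi(s),
\]
is a map of free modules of rank $m$. At each closed point of $B_{12}$ the function $\phi$ separates the $m$th roots of $u$, so the map is an isomorphism. By \eqref{split} and Lemma \ref{cylinder} we can choose an isomorphism $\theta$ between the pullbacks of $W^{(1)}$ and $W^{(2)}$ to $B_{12}$.

The isomorphism $\theta$ determines a descent datum for the \'etale cover $B_1\sqcup B_2\to\A^1$. Indeed, $B_2\times_{\A^1}B_2$ is the disjoint union of the diagonal and a curve lying over $B_1$. On the diagonal we use the identity, and on the other curve we use $\theta$ to identify both pullbacks of $W^{(2)}$ with the pullback of $W^{(1)}$. The cocycle condition holds over $B_1$ by construction, and the only remaining points of the triple fibre product lie on the small diagonal. Descent is effective for affine morphisms.

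\begin{defn}
We let $u\colon W=W_m\to\A^1$ be the affine morphism obtained by gluing $W^{(1)}$ and $W^{(2)}$ in this way.
\end{defn}

\begin{prop}\label{structure}
The scheme $W$ is a smooth irreducible affine fourfold, and $u\colon W\to\A^1$ is a smooth morphism. Moreover:
\begin{enumerate}
\item Over $\A^1\setminus(\Xi\cup\{0\})$, it is isomorphic to $Y\times\A^1$.
\item Its fibre over $0$ is isomorphic to $\A^3$.
\item Over $\C^\times$ it is a locally trivial fibre bundle in the analytic topology.
\end{enumerate}
\end{prop}

\begin{proof}
Smoothness can be checked on the \'etale cover, and (1) and (2) hold by construction. A smooth scheme over $\A^1$ with irreducible generic fibre is irreducible. For (3), recall that $B_2\to\C^\times$ is \'etale and surjective, so it suffices to consider the family $pw=s^m-u$. A local choice of $u^{1/m}$ trivializes it: dividing $w$ by $u$ and $s$ by $u^{1/m}$ turns the equation into $pw=s^m-1$.
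\end{proof}

\begin{rem}
The local model behind the gluing is a morphism from $\A^4$ to a threefold $pq=g(u,v)$. When $g$ is replaced by a nodal cubic, this is the morphism given by the invariants of Winkelmann's free action of $\C$ on $\C^4$ with non-Hausdorff orbit space \citep{winkelmann}.
\end{rem}

\section{Contractibility}\label{sec:contractibility}

By Proposition \ref{structure}, the points of $\Xi$ no longer play any role in the topology of $W$. What remains is to understand a single fibre and the monodromy around the origin.

\subsection{Cohomology of a fibre}
Fix $u$ with $0<|u|<1$, and let $Y_u$ be the corresponding fibre of $Y$. For each pair $(r,s)$ with $r^2=u=s^m$, it contains the affine line
\[
\ell_{r,s}=\{x+ry=0,\ v=\phi(s)\}.
\]

\begin{lem}\label{fibre}
The surface $Y_u$ is simply connected, and its reduced integral cohomology is concentrated in degree two. For fixed $r$, the group $H^2(Y_u,\Z)$ is generated by the $m$ classes $[\ell_{r,s}]$, subject to the single relation $\sum_s[\ell_{r,s}]=0$. Moreover, $[\ell_{-r,s}]=-[\ell_{r,s}]$.
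\end{lem}

\begin{proof}
Use the coordinates \eqref{split}. The divisor of $p$ is the disjoint union of the $m$ lines $\ell_{r,s}$, each with multiplicity one. Its complement is $\C^\times\times\C$, with coordinates $(p,v)$. The fundamental group of the complement surjects onto $\pi_1(Y_u)$ and is generated by a small loop around one of the lines, so $\pi_1(Y_u)=1$. The Gysin sequence gives $H^i(Y_u,\Z)=0$ for $i>2$, and an exact sequence
\[
H^1(\C^\times\times\C,\Z)=\Z\xrightarrow{(1,\dots,1)}\Z^m\longrightarrow H^2(Y_u,\Z)\longrightarrow 0.
\]
Finally, $\ell_{r,s}+\ell_{-r,s}$ is the divisor of the function $v-\phi(s)$.
\end{proof}

\subsection{Monodromy}
Let $W^\times=u^{-1}(\C^\times)\subset W$.

\begin{lem}\label{circle}
The map $u\colon W^\times\to\C^\times$ induces isomorphisms on fundamental groups and on integral cohomology.
\end{lem}

\begin{proof}
The map is a fibre bundle with simply connected fibre $Y_u\times\C$, which gives the first assertion. Let $\mu$ be the monodromy on $H^2$ of the fibre. By Lemma \ref{fibre} and the Wang sequence, the second assertion follows if $1-\mu$ is invertible.

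We compute $\mu$ on the circle $|u|=1/2$, where $W$ agrees with $Y\times\A^1$. The lines $\ell_{r,s}$ move holomorphically with $u$, so their classes are flat local sections. One turn around the circle replaces $(r,s)$ by $(-r,\zeta s)$, where $\zeta=e^{2\pi i/m}$. Therefore
\[
\mu[\ell_{r,s}]=[\ell_{-r,\zeta s}]=-[\ell_{r,\zeta s}].
\]
In other words, $H^2(Y_u,\Z)\cong\Z[z]/(1+z+\dots+z^{m-1})$, and $\mu$ is multiplication by $-z$. Since $m$ is odd, the polynomial $1+z+\dots+z^{m-1}$ takes the value $1$ at $z=-1$. Hence $1+z$ is a unit in this ring.
\end{proof}

\subsection{Proof of contractibility}

\begin{proof}[Proof of Theorem \ref{contractible}]
By Proposition \ref{structure} it only remains to show that $W$ is contractible. The complement of $W^\times$ is a smooth divisor isomorphic to $\A^3$, along which $u$ vanishes to first order. By Lemma \ref{circle}, a small loop around this divisor generates $\pi_1(W^\times)$. Since $\pi_1(W^\times)\to\pi_1(W)$ is surjective, $W$ is simply connected. In the Gysin sequence
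\[
\dots\to H^{i-2}(\A^3,\Z)\to H^i(W,\Z)\to H^i(W^\times,\Z)\to H^{i-1}(\A^3,\Z)\to\cdots
\]
the residue map $H^1(W^\times,\Z)\to H^0(\A^3,\Z)$ is an isomorphism, as it sends the generator $\frac{1}{2\pi i}\,du/u$ to $1$. Together with Lemma \ref{circle}, this gives $H^i(W,\Z)=0$ for $i>0$. The homology of $W$ is finitely generated, so it vanishes in positive degrees too. The theorems of Hurewicz and Whitehead now show that $W$ is contractible.
\end{proof}

\begin{rem}\label{threefold}
One can dispense with the factor $\A^1$ at the cost of leaving the category of schemes. \'Etale locally near a point of $\Xi$, an ordering of the roots of $g(u,-)$ exhibits $X\to\A^1$ as a pullback of the family $pq=\prod_{i=1}^m(v-e_i)$ with $\sum e_i=0$. That family has a simultaneous resolution which is a $C^\infty$ fibre bundle over the space of parameters $e_i$ \citep[Section 4.2]{slodowy}. Pulling it back gives a small resolution $\widetilde X\to X$, where $\widetilde X$ is a smooth separated algebraic space of dimension three. The map $\widetilde X\to\A^1$ is a fibre bundle over $\C^\times$, so the proof above shows that $\widetilde X$ is contractible. For large $m$ it is irrational, by Lemma \ref{conic} and Theorem \ref{irrational}. It is not a scheme, since its exceptional curves are complete and homologous to zero.
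\end{rem}

\section{Irrationality}\label{sec:irrationality}

Throughout this section $F=\C(u,v)$ is the function field of $\P^2$. Apart from algebraic closures, all fields are finitely generated over $\C$. A \emph{function field} $L/k$ is an extension in which $k$ is algebraically closed. We call it \emph{rationally connected} if it has a smooth projective model which is geometrically rationally connected. In that case $L'/k$ is rationally connected for every intermediate field $L'$. Given $\beta\in\Br(L)$ and a normal model $V$ of $L$, we write $R_V$ for the reduced divisor along which $\beta$ is ramified. A Brauer class and its images in larger fields are denoted by the same letter.

Our aim is to show that if $\alpha\in\Br(F)$ is very ramified, then a rationally connected fibration over $\P^2$ admits no second fibration with ``simple'' fibres, except for those whose fibres are contracted by the map to $\P^2$. The simplicity of a fibre has to take the ramification of $\alpha$ into account, so we begin by making this precise.

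\subsection{Complexity of a Brauer class}

\begin{defn}
Let $L/k$ be a function field and let $\beta\in\Br(L)$. We say that $(L/k,\beta)$ has \emph{complexity at most $d$} if there exist a model $V\subset\P^d_k$ of degree at most $d$ and a hypersurface $E\not\supset V$ of degree at most $d$, such that $V\setminus E$ is smooth and $\beta$ is unramified along all of its prime divisors. We call $(V,E)$ a \emph{presentation} of complexity at most $d$.
\end{defn}

In the next three lemmas, ``bounded'' means bounded in terms of the numerical data in the statement. In particular the bounds are independent of $k$ and $\beta$. We use the method of spreading out recalled in Subsection \ref{spreading}.

\begin{lem}\label{subfield}
Let $(V,E)$ be a presentation of $(L/k,\beta)$ of complexity at most $d$. Let $h\colon V\dashrightarrow\P^d_k$ be a rational map whose graph has degree at most $d$ in the Segre embedding, and let $Q$ be the closure of its image. Suppose that $k(Q)$ is algebraically closed in $L$, and that $\beta$ is the image of $\beta'\in\Br(k(Q))$. Then $(k(Q)/k,\beta')$ has bounded complexity.
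\end{lem}

\begin{proof}
The generic fibre of $h$ is geometrically integral. So there are a hypersurface $E'\not\supset Q$ and an open subset $\Omega\subset V\setminus E$ such that $Q\setminus E'$ is smooth and $h\colon\Omega\to Q\setminus E'$ is a smooth surjective morphism with geometrically integral fibres. This condition does not involve the Brauer classes, and the triples $(V,E,h)$ vary in a family of finite type. By spreading out, $Q$ has bounded degree and $E'$ may be chosen of bounded degree.

Let $B$ be a prime divisor of $Q\setminus E'$. Its preimage in $\Omega$ is a prime divisor $B'$ of multiplicity one, and $k(B)$ is algebraically closed in $k(B')$. Hence the map $H^1(k(B),\Q/\Z)\to H^1(k(B'),\Q/\Z)$ is injective. It takes the residue of $\beta'$ along $B$ to the residue of $\beta$ along $B'$, which is zero.
\end{proof}

\subsection{Adjoint fibrations}
A rationally connected variety of bounded complexity can be fibred over a smaller one, again of bounded complexity.

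\begin{lem}\label{adjoint}
For every $d$ there are an integer $d'$ and a rational number $0<\delta\leq 1/2$ with the following property. Let $L/k$ be rationally connected with $L\neq k$, and let $(L/k,\beta)$ have complexity at most $d$. Then there are a smooth projective model $V$ of $L/k$ and an ample $\Q$-divisor $H$ on $V$ such that:
\begin{enumerate}
\item $R_V$ has simple normal crossings and $H-\delta R_V$ is ample.
\item $K_V+H$ is $\Q$-linearly equivalent to an effective divisor and is not big.
\item Let $L'\subset L$ be generated over $k$ by the ratios of sections of multiples of $K_V+H$. If $\beta$ is the image of $\beta'\in\Br(L')$, then $(L'/k,\beta')$ has complexity at most $d'$.
\end{enumerate}
\end{lem}

\begin{proof}
The pairs underlying presentations of complexity at most $d$ vary in a family of finite type. We may therefore consider a family $(\mathcal V_0,\mathcal E)\to P$ over an integral base, and we are free to shrink $P$. After doing so there is a simultaneous log resolution $\mathcal V\to\mathcal V_0$. That is, $\mathcal V$ is smooth and projective over $P$, it contains $\mathcal V_0\setminus\mathcal E$, and the complement $\mathcal B$ is a relative simple normal crossing divisor. Rational connectedness is a deformation invariant \citep[IV.3.11]{kollarbook}, so we may assume that all fibres are rationally connected of positive dimension.

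The canonical divisor of the geometric generic fibre is then not pseudo-effective. By Theorem \ref{mmp}(3), a suitable rational multiple $\mathcal H$ of a relatively ample divisor makes $K_{\mathcal V}+\mathcal H$ pseudo-effective and not big over $P$. Represent $\mathcal H$ by a general effective divisor with small coefficients, and apply Theorem \ref{mmp}(2). We get a log terminal model and a contraction
\[
\mathcal V\dashrightarrow\mathcal V'\longrightarrow\mathcal Q
\]
over $P$, with $\dim\mathcal Q<\dim\mathcal V$. On a common resolution of $\mathcal V$ and $\mathcal V'$, the pullback of $K_{\mathcal V}+\mathcal H$ is $\Q$-linearly equivalent to the pullback of a relatively ample divisor on $\mathcal Q$ plus an effective divisor exceptional over $\mathcal V'$.

After shrinking $P$, the same description holds for the fibres $V\dashrightarrow V'\to Q$ over every field-valued point of $P$. This proves (2) and shows that $L'=k(Q)$. This field is algebraically closed in $L$, and the graph of the rational map to $Q$ has bounded degree. So (3) follows from Lemma \ref{subfield}.

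Finally, $R_V$ is contained in the fibre of $\mathcal B$. After shrinking $P$ and passing to a finite \'etale cover, the components of $\mathcal B$ have geometrically irreducible fibres. There are finitely many reduced divisors $\mathcal B'\leq\mathcal B$. We choose $\delta$ so that all the divisors $\mathcal H-\delta\mathcal B'$ are relatively ample, and this gives (1).
\end{proof}

\subsection{Contractions of varieties of Fano type}
The other source of bounded complexity is Birkar's theorem.

\begin{lem}\label{fano}
Fix $n$ and $\delta>0$. Let $h\colon V\to Q$ be a contraction of geometrically integral normal projective varieties over $k$, with $\dim Q<\dim V\leq n$, and let $\beta\in\Br(k(Q))$. Suppose that $K_V$ is $\Q$-Cartier, and that there is a big boundary $\Theta$ such that $(V,\Theta)$ is $\frac12$-lc and
\[
K_V+\Theta\sim_\R 0,\qquad\Theta\geq\delta R_V.
\]
Then $k(Q)/k$ is rationally connected and $(k(Q)/k,\beta)$ has bounded complexity.
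\end{lem}

\begin{proof}
Let $e=\dim V$ and $\overline V=V_{\bar k}$. The variety $\overline V$ is of Fano type, so it is rationally connected, and the first assertion follows. We write $D\preceq D'$ when $D'-D$ is pseudo-effective.

\emph{Step 1: a polarization over $\bar k$.} By Theorem \ref{bab}(1) there is a very ample divisor $H_0$ on $\overline V$ of bounded degree. We claim that $H_0\preceq-cK_{\overline V}$ for a bounded number $c>0$.

For small $\eta>0$ the pair $(\overline V,(1+\eta)\Theta)$ is klt, and its log canonical divisor is $\R$-linearly equivalent to the big divisor $-\eta K_{\overline V}$. Let $V_0$ be its log canonical model. Then $-K_{V_0}$ is ample. Since $K_V+\Theta\sim_\R0$, pushing forward to $V_0$ does not change the discrepancies of $(\overline V,\Theta)$, so $V_0$ is $\frac12$-lc. Let $N$ be the pullback of $-K_{V_0}$ to a common resolution of $\overline V$ and $V_0$. By Theorem \ref{bab}(2), $N^e$ is bounded away from zero. On this resolution we have
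\[
N\preceq-K_{\overline V}\preceq(e+1)H_0,
\]
where the second inequality is \eqref{effective}. So $N^{e-1}\cdot H_0\leq(e+1)^{e-1}H_0^e$ is bounded. Siu's inequality shows that $cN-H_0$ is big for a bounded $c$, and the claim follows.

\emph{Step 2: a polarization over $k$.} The group $\Pic(\overline V)$ is free abelian. Its rank is bounded, because Betti numbers are bounded in a family of finite type. The Galois group of $k$ acts on it through a finite group, whose order is bounded by Minkowski's theorem. Let $H_1$ be the sum of the classes in the Galois orbit of $H_0$. Each of them is very ample and satisfies the inequality of Step 1, since $K_{\overline V}$ is invariant. Using \eqref{effective} again, we see that $H_1$ has bounded degree, and hence that $h^0(H_1)$ is bounded.

The obstruction to descending $H_1$ to $V$ is the class in $\Br(k)$ of the Severi--Brauer variety $|H_1|$, which is killed by $h^0(H_1)$. So a bounded multiple of $H_1$ descends to a very ample divisor $H$ on $V$. It embeds $V$ with bounded degree in a projective space $\P^l_k$ of bounded dimension, and $H\preceq-c'K_V$ for a bounded $c'$.

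\emph{Step 3: the ramification and the fibres.} By \eqref{effective},
\[
\delta R_V\cdot H^{e-1}\leq-K_V\cdot H^{e-1}\leq(e+1)H^e,
\]
so $R_V$ has bounded degree. By spreading out, some hypersurface $E\not\supset V$ of bounded degree contains $R_V$ and the singular locus of $V$. Thus $(V,E)$ is a presentation of bounded complexity.

Let $G$ be the geometric generic fibre of $h$. The pair $(G,\Theta|_G)$ also satisfies the hypotheses of Theorem \ref{bab}(1), so $G$ has a very ample divisor $H_G$ of bounded degree. Since
\[
H|_G\preceq-c'K_G\preceq c'(e+1)H_G,
\]
the degree of $G$ in $\P^l$ is bounded. Its Hilbert polynomial $\chi$ therefore lies in a fixed finite set.

\emph{Step 4: the base.} Choose a dense affine open subset $Q^\circ\subset Q$ over which $h$ is flat with geometrically integral fibres. We get a morphism $Q^\circ\to\Hilb^\chi(V)$ which is injective on geometric points. Its image consists of the geometrically integral subschemes contained in $h^{-1}(Q^\circ)$. Indeed, such a subscheme maps to a point of the affine variety $Q^\circ$, and it has the same Hilbert polynomial as the fibre containing it. In particular the image is open.

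So $Q$ is birational to a reduced irreducible component of $\Hilb^\chi(V)$, and the graph of $V\dashrightarrow\Hilb^\chi(\P^l)$ is an irreducible component of the universal subscheme over $\Hilb^\chi(V)$. These universal subschemes vary in a family of finite type, so their components have bounded degree with respect to a fixed projective embedding of $\Hilb^\chi(\P^l)$. We conclude by Lemma \ref{subfield}.
\end{proof}

\subsection{Fibrations over a very ramified plane}
We say that $\alpha\in\Br(F)$ is \emph{$m$-ramified} if it is ramified along an irreducible plane curve of degree at least $m$ with no singularities other than nodes. The main result of this section is the following.

\begin{thm}\label{rigid}
For all $n$ and $d$ there exists $m$ with the following property. Let $\alpha\in\Br(F)$ be $m$-ramified, and let $L/F$ be rationally connected, with $L$ of transcendence degree at most $n$ over $\C$. Let $k\subset L$ be a subfield such that $L/k$ is rationally connected and $(L/k,\alpha)$ has complexity at most $d$. Then $F\subset k$.
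\end{thm}

The proof is by induction on $n$, and the next proposition contains the inductive step. As in the proof of the Sarkisov program in \citep{haconmckernan}, we move along the boundary of the pseudo-effective cone until we reach a corner. There we find a variety of Fano type to which Lemma \ref{fano} applies.

\begin{prop}\label{positivity}
Suppose that Theorem \ref{rigid} holds for $n-1$ and all $d$. For every rational number $0<\delta\leq1/2$ there exists $m$ with the following property. Let $\alpha$ be $m$-ramified. Let $f\colon Z\to\P^2$ be a surjective morphism from a smooth projective variety of dimension at most $n$, such that $\C(Z)/F$ is rationally connected and the ramification divisor $R_Z$ of $\alpha$ has simple normal crossings. Let $M$ be a semiample and big $\Q$-divisor such that
\[
D=K_Z+\delta R_Z+M
\]
is pseudo-effective. Then $F$ is contained in the field generated by the ratios of sections of multiples of $D$.
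\end{prop}

\begin{proof}
Let $d_1$ be the bound given by Lemma \ref{fano} for $n$ and $\delta$. Choose $m>3/\delta$ so that Theorem \ref{rigid} holds for $(n-1,d_1)$ with this $m$. Let $A$ be the preimage in $Z$ of a general line.

It is enough to show that $D-\varepsilon A$ is pseudo-effective for some $\varepsilon>0$. Indeed, the same then holds for all smaller $\varepsilon>0$. Since $M$ is nef and big, $\delta R_Z+M-\varepsilon A$ is $\Q$-linearly equivalent to a big klt boundary for small rational $\varepsilon$. By Theorem \ref{mmp}(1), some multiple of $D-\varepsilon A$ has a nonzero section. Multiplying a power of it by sections pulled back from $\P^2$ gives sections of a multiple of $D$ whose ratios generate $F$.

Suppose first that $\dim Z=2$, so that $f$ is birational. Let $C$ be a nodal curve of degree at least $m$ along which $\alpha$ is ramified. The pair $(\P^2,\delta C)$ is canonical, because $\delta C$ has multiplicity at most one at every point. Since $R_Z$ contains the strict transform of $C$, we get
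\[
K_Z+\delta R_Z\geq f^*(K_{\P^2}+\delta C)\sim_\Q(\delta\deg C-3)A,
\]
and $\delta\deg C-3>0$.

Now let $\dim Z>2$. The generic fibre of $f$ is rationally connected of positive dimension and does not meet $R_Z$. So the least real number $\tau$ for which $K_Z+\delta R_Z+\tau M$ is pseudo-effective on this fibre satisfies $0<\tau\leq1$. For $y\in\R$ put
\[
D_y=K_Z+\delta R_Z+\tau M+yA.
\]
No $D_y$ is big, since its restriction to the generic fibre is not big. By Theorem \ref{mmp}(1), applied over $\P^2$, the divisor $D_y$ is pseudo-effective for $y\gg0$. Let $y_0$ be the least real number for which it is pseudo-effective. If $y_0<0$ we are done, because $D+y_0A=D_{y_0}+(1-\tau)M$. We assume that $y_0\geq0$ and derive a contradiction.

\emph{Step 1: the fibration defined by $D_{y_0}$.} Both $M$ and $A$ are semiample. Using general members of large multiples of them, we can write $D_{y_0}\sim_\R K_Z+\Theta$, where $\Theta\geq\delta R_Z$ is big, has simple normal crossing support, and has coefficients at most $1/2$. In particular $(Z,\Theta)$ is $\frac12$-lc. By Theorem \ref{mmp}(2) there are a log terminal model $Z\dashrightarrow Z'$ and a contraction $Z'\to U$ such that $K_{Z'}+\Theta'$ is $\R$-linearly equivalent to the pullback of an ample $\R$-divisor on $U$. Here and below, primes denote pushforwards of divisors.

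We claim that $A'$ is not big over $U$. If it were, then $K_{Z'}+\Theta'+\eta A'$ would be big for all small $\eta>0$. Pull this divisor back to a common resolution and push it forward to $Z$. The result is a big divisor of the form
\[
K_Z+\Theta+\eta A-\Phi+\eta\Phi_1,
\]
where $\Phi$ and $\Phi_1$ are independent of $\eta$ and are supported on the divisors contracted by $Z\dashrightarrow Z'$. By the definition of a log terminal model, each of these divisors has positive coefficient in $\Phi$. So $\Phi-\eta\Phi_1\geq0$ for small $\eta$, and $D_{y_0+\eta}$ is big. This is impossible, which proves the claim.

\emph{Step 2: an intermediate fibration.} For small $\eta>0$ the pair $(Z',\Theta'+\eta A')$ is klt, and over $U$ its log canonical divisor is $\R$-linearly equivalent to $\eta A'$. Applying Theorem \ref{mmp}(2) over $U$, we get a log terminal model $Z'\dashrightarrow Z''$ and contractions
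\[
Z''\xrightarrow{\ h\ }T\longrightarrow U
\]
such that $A''$ is numerically trivial over $T$. By Step 1, $\dim T<\dim Z$.

The rational map $Z''\dashrightarrow\P^2$ is given by a subsystem of $|A''|$. On a general fibre of $h$ this system is numerically trivial, so the map is constant there. Since the general fibre is irreducible, it follows that $F\subset\C(T)$. In particular, $\C(T)/F$ is rationally connected.

\emph{Step 3: the induction hypothesis.} Put $k=\C(U)$. The divisors $K_{Z'}+\Theta'$ and $K_{Z''}+\Theta''$ are pulled back from $U$, so the two pairs have the same discrepancies, and $(Z'',\Theta'')$ is $\frac12$-lc. The boundary $\Theta''$ is big. It satisfies $\Theta''\geq\delta R_{Z''}$, because every prime divisor of $Z''$ is also a divisor of $Z$. Hence Lemma \ref{fano} applies to the contraction that $h$ induces between the generic fibres over $U$. It shows that $\C(T)/k$ is rationally connected and that $(\C(T)/k,\alpha)$ has complexity at most $d_1$. As $\dim T\leq n-1$, our choice of $m$ gives $F\subset k$.

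So some resolution $\widehat U$ of $U$ maps to $\P^2$ compatibly with $f$. On $\widehat U$, the pullback of the ample divisor from Step 1 is big, and it stays big after subtracting a small multiple of the pullback of a line. Pull back to a resolution dominating $Z$, $Z'$ and $\widehat U$, and push forward to $Z$. We find that $D_{y_0}-\varepsilon A$ is pseudo-effective for small $\varepsilon>0$. This contradicts the choice of $y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
For $n\leq1$ there is no such field $L$. Assume that the theorem holds for $n-1$. Let $d'$ and $\delta$ be given by Lemma \ref{adjoint}. Choose $m$ large enough for Proposition \ref{positivity} with this $\delta$, and for Theorem \ref{rigid} with the data $(n-1,d')$.

If $L=k$ there is nothing to prove. Otherwise let $V$, $H$ and $L'$ be as in Lemma \ref{adjoint}, applied with $\beta=\alpha$. Embed $V$ in $\P^l_k$ by a multiple $j(H-\delta R_V)$. Let $U$ be a projective model of $k/\C$, and let $Z$ be a resolution of the closure of $V$ in $\P^l\times U$. We choose $Z$ so that it maps to $\P^2$ and so that $R_Z$ has simple normal crossings. Its generic fibre $Z_k$ comes with a birational morphism $\pi\colon Z_k\to V$.

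Let $M$ be the sum of the pullbacks of $\frac1j\mathcal O_{\P^l}(1)$ and of an ample divisor on $U$. Then $M$ is semiample and big. Put $D=K_Z+\delta R_Z+M$. The pair $(V,\delta R_V)$ is canonical, since $R_V$ has simple normal crossings and $\delta\leq1/2$. Therefore
\[
D|_{Z_k}\sim_\Q\pi^*(K_V+H)+(\text{an effective $\pi$-exceptional divisor}).
\]
By Lemma \ref{adjoint}(2), a multiple of $D|_{Z_k}$ has a nonzero section. If the divisor on $U$ is sufficiently ample, then so does a multiple of $D$.

Proposition \ref{positivity} now shows that $F$ lies in the field generated by the ratios of sections of multiples of $D$. These sections restrict to sections of multiples of $K_V+H$, so $F\subset L'$. The extensions $L'/F$ and $L'/k$ are rationally connected, and $(L'/k,\alpha)$ has complexity at most $d'$ by Lemma \ref{adjoint}(3). Since $K_V+H$ is not big, $L'$ has transcendence degree at most $n-1$. The induction hypothesis gives $F\subset k$.
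\end{proof}

\subsection{Proof of irrationality}
We can now deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{irrational}]
Let $\alpha$ be the Brauer class of $Y$ and put $L=\C(Y\times\P^j)$. Then $L/F$ is rationally connected and $\alpha$ vanishes in $\Br(L)$. If $Y\times\P^j$ is rational, then $L/\C$ is rationally connected and $(L/\C,\alpha)$ has complexity at most $j+3$. Let $m_0$ be the number given by Theorem \ref{rigid} for $n=d=j+3$. Taking $k=\C$ we obtain $F\subset\C$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{unbounded}]
By Theorem \ref{contractible}, the variety $W_m\times\A^{n-4}$ is smooth, affine and contractible for every odd $m\geq 3$. It is birational to $Y_m\times\P^{n-3}$. By Lemmas \ref{nodal} and \ref{conic} it is unirational, and the Brauer class of $Y_m$ is $m$-ramified. Theorem \ref{irrational} shows that it is irrational for large $m$.

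Now fix a bounded family of projective varieties. There is a number $d$ such that the function field of each member, with the zero Brauer class, has complexity at most $d$ over $\C$. Unirational varieties are rationally connected. So Theorem \ref{rigid}, again with $k=\C$, shows that $W_m\times\A^{n-4}$ is birational to a member of the family for only finitely many $m$.
\end{proof}

\appendix
\section{Preliminaries from birational geometry}\label{sec:appendix}

We collect here the results used in Section \ref{sec:irrationality}. The algebraic closure of a field finitely generated over $\C$ is abstractly isomorphic to $\C$, so statements about complex varieties apply to all the geometric generic fibres that we consider.

\subsection{Residues}
A reference is \citep[Chapter 1]{cts}. A discrete valuation of $L$ with residue field $\kappa$ of characteristic zero defines a residue map $\Br(L)\to H^1(\kappa,\Q/\Z)$. A class is \emph{ramified} at the valuation if its residue is nonzero. Under an extension of discretely valued fields, the residue is restricted to the new residue field and multiplied by the ramification index. It vanishes if the class comes from a subfield on which the valuation is trivial. Every class extends to a dense open subset of any model, and it is unramified at all divisorial valuations centred there. By resolving the complement of that subset, we can make the ramification divisor have simple normal crossings.

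The Brauer class of the conic $x^2-ay^2=bz^2$ is the quaternion class $(a,b)$, and it vanishes over the function field of the conic. If $a$ is a unit and $b$ is a uniformizer, its residue is the class of $a$ in $\kappa^\times$ modulo squares.

\subsection{Minimal models}
We use the terminology of \citep{bchm}, and boundaries are allowed to have real coefficients. A \emph{contraction} is a projective morphism $h$ with $h_*\mathcal O=\mathcal O$. A log terminal model $Z\dashrightarrow Z'$ of $(Z,\Theta)$ is $\Q$-factorial and extracts no divisors. On a common resolution, the pullback of $K_Z+\Theta$ is the pullback of $K_{Z'}+\Theta'$ plus an effective divisor which is exceptional over $Z'$ and contains every divisor contracted by $Z\dashrightarrow Z'$. In particular discrepancies do not decrease.

\begin{thm}[Birkar--Cascini--Hacon--McKernan]\label{mmp}
Let $Z\to U$ be a projective morphism of normal quasi-projective complex varieties. Let $(Z,\Theta)$ be a klt pair such that $\Theta$ is big over $U$ and $K_Z+\Theta$ is pseudo-effective over $U$.
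\begin{enumerate}
\item The divisor $K_Z+\Theta$ is $\R$-linearly equivalent over $U$ to an effective divisor.
\item There is a log terminal model $Z\dashrightarrow Z'$ over $U$, and $K_{Z'}+\Theta'$ is semiample over $U$. Thus it is $\R$-linearly equivalent to the pullback of a relatively ample $\R$-divisor under a contraction $Z'\to T$ over $U$. The contraction is birational exactly when $K_Z+\Theta$ is big over $U$, and then $T$ is the log canonical model.
\end{enumerate}
In addition:
\begin{enumerate}
\item[(3)] If $V$ is smooth and projective, $K_V$ is not pseudo-effective and $H$ is an ample divisor, then the least $t$ for which $K_V+tH$ is pseudo-effective is rational.
\end{enumerate}
\end{thm}

These are Theorem D, Theorem 1.2 together with Corollary 3.9.2, and Corollary 1.1.7 of \citep{bchm}, respectively.

\subsection{Boundedness of Fano varieties}
A pair is \emph{$\epsilon$-lc} if all its log discrepancies are at least $\epsilon$.

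\begin{thm}[Birkar]\label{bab}
Fix a positive integer $e$ and a real number $\epsilon>0$.
\begin{enumerate}
\item The complex projective varieties $V$ of dimension $e$ which carry a big boundary $\Theta$, with $(V,\Theta)$ $\epsilon$-lc and $K_V+\Theta\sim_\R0$, form a bounded family.
\item There is a positive integer $j$ such that $|-jK_V|$ defines a birational map for every $\epsilon$-lc Fano variety $V$ of dimension $e$.
\end{enumerate}
\end{thm}

See \citep[Corollary 1.2]{birkar21} and \citep[Theorem 1.2]{birkar19}. A variety as in (1) is of Fano type, and is therefore rationally connected \citep{zhang}. By Kawamata--Viehweg vanishing, a numerically trivial line bundle on it has a nonzero section. So its Picard group is free abelian of rank at most $b_2(V)$.

We also use two facts about positivity. If $H$ is very ample on a normal projective variety $V$ of dimension $e$, then
\begin{equation}\label{effective}
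|K_V+(e+1)H|\neq\emptyset.
\end{equation}
Indeed, on a resolution $h^0(K+jH)$ is a polynomial of degree $e$ in $j\geq1$, again by vanishing, so it is nonzero for some $j\leq e+1$. The second fact is \emph{Siu's inequality}: if $N_1$ and $N_2$ are nef $\Q$-divisors on a projective variety of dimension $e$ and $N_1^e>e\,N_1^{e-1}\cdot N_2$, then $N_1-N_2$ is big \citep[Theorem 2.2.15]{lazarsfeld}.

\subsection{Spreading out}\label{spreading}
The geometrically reduced equidimensional subschemes of $\P^d$ of degree at most $d$ have finitely many Hilbert polynomials \citep[Corollaire 6.11]{kleiman}. Hence such a subscheme, defined over a field $k\supset\C$, is the fibre of a fixed family at a $k$-point of a $\C$-scheme $P$ of finite type. The same holds for finite tuples of them, and for rational maps given by their graphs.

Suppose that we want to carry out a construction, with uniform bounds, for all fibres satisfying some constructible conditions. By noetherian induction it suffices to treat an integral base $P$, and we may replace $P$ by a dense open subset. Either the conditions fail on such a subset, or they hold at the generic point. In the second case we carry out the construction over $\C(P)$ and extend it over a dense open subset of $P$. At a $k$-point of that subset, the resulting objects are defined over $k$ and have bounded degree.

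\end{document}
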